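\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,esint}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{claim}{Claim}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\def\Ric{\mathrm{Ric}}
\def\Rm{\mathrm{Rm}}
\def\Sc{\mathcal{R}}
\def\V{\mathrm{Vol}}
\def\tr{\operatorname{tr}}
\def\PIC{\mathrm{C}_{\mathrm{PIC1}}}
\def\e{\varepsilon}
\def\C{\mathbb{C}}
\def\R{\mathbb{R}}

\begin{document}

\title[Harnack inequality under weakly PIC1]{Harnack inequality and quadratic curvature decay on weakly PIC1 manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a differential Harnack inequality for Ricci flows with weakly PIC1 curvature. It has explicit error terms and holds on time intervals much longer than the curvature scale. We use it to extend Shi's long-time existence Theorem from the K\"ahler-Ricci flow to weakly PIC1 manifolds of dimension $n\geq4$, with no smallness and no volume assumption. In particular, if such a manifold has bounded curvature and its scalar curvature decays quadratically in the uniform average sense, then its Ricci flow is immortal and of Type III. Moreover its universal cover has Euclidean volume growth and is diffeomorphic to $\R^n$.
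\end{abstract}

\maketitle

\section{Introduction}

Let $(M^n,g_0)$ be a complete non-compact Riemannian manifold with scalar curvature $\Sc\geq0$. We ask what a bound on the scaling invariant quantity
$$k(x,r)=r^2\fint_{B_{g_0}(x,r)}\Sc(g_0)\,d\mathrm{vol}_{g_0}$$
says about the Ricci flow of $g_0$ and about the geometry at infinity.

For K\"ahler manifolds with non-negative bisectional curvature the answer is known. Shi \cite{Shi1997} proved that if the curvature is bounded and $k$ is uniformly bounded, then the K\"ahler-Ricci flow exists for all time and its curvature is $O(t^{-1})$. When the bisectional curvature is positive, boundedness of $k$ is equivalent to Euclidean volume growth, by work of Ni, Ni-Tam and Liu; see \cite{Liu2016} and the account in \cite{ChanLee2026}.

Chan-Lee \cite{ChanLee} asked how much of Shi's Theorem survives for the Ricci flow. They obtained long-time existence under weakly PIC1 curvature when $\int_0^\infty s^{-1}k(x,s)\,ds$ is uniformly small, and a gap Theorem when the complex sectional curvature is non-negative. Deruelle-Lee-Schulze-Simon-Topping \cite{DLSST} extended the gap Theorem to weakly PIC1, again for small data. Large values of $k$ have been treated in dimension three by Chan-Lee-Li \cite{ChanLeeLi}. In higher dimensions, Chan-Lee \cite{ChanLee2026} recently showed that non-negative complex sectional curvature and bounded $k$ force the universal cover to have Euclidean volume growth. That curvature condition comes with the Cheeger-Gromoll exhaustion and with Brendle's Harnack inequality \cite{Brendle2009}. Neither tool is available under weakly PIC1.

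To fix notation, extend the metric and the curvature tensor complex multilinearly, and write $v\cdot W$ for the bilinear product. A complex vector $W$ is isotropic if $W\cdot W=0$. We say that $\Rm$ is weakly PIC1, written $\Rm\in\PIC$, if
$$\Rm(v,W,\bar v,\bar W)\geq0\quad\text{whenever}\quad W\cdot W=v\cdot W=0.$$
For $n=3$ this means $\Ric\geq0$. We call a complete smooth Ricci flow on $M\times[0,T)$ \emph{admissible} if $\Rm(g(t))\in\PIC$ and $t|\Rm|$ is bounded on $M\times(0,T']$ for each $T'<T$. A weakly PIC1 metric is the initial value of an admissible flow in each of the following cases:
\begin{enumerate}
\item[(a)] its curvature is bounded \cite{Shi1989,BS2009};
\item[(b)] $\inf_x\V(B(x,1))>0$ \cite{Lai2019,LeeTam2022};
\item[(c)] it satisfies the hypotheses of \cite[Theorem 1.2]{ChanLee} at some scale.
\end{enumerate}
Our main result is the following.

\begin{thm}\label{thm:main}
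For $n\geq4$ and $\Lambda\geq1$ there exist $A,v>0$, depending only on $n$ and $\Lambda$, with the following property. Let $(M^n,g_0)$ be non-compact and the initial value of an admissible flow. Suppose $k(x,r)\leq\Lambda$ for all $x\in M$ and all $r\geq r_0>0$. Then
\begin{enumerate}
\item[(I)] the flow extends to an admissible flow on $M\times[0,+\infty)$, and $|\Rm(g(t))|\leq At^{-1}$ for $t\geq r_0^2$;
\item[(II)] the universal cover of $(M,g_0)$ has asymptotic volume ratio at least $v$;
\item[(III)] the universal cover is diffeomorphic to $\R^n$.
\end{enumerate}
\end{thm}

In case (a) the hypothesis on curvature decay is that of Shi. The constant $\Lambda$ is arbitrary, and the manifold may be collapsed. Conclusion (II) is false if weakly PIC1 is replaced by non-negative sectional curvature, see Remark~\ref{rem:example}. For long-time existence alone, no rate of decay is needed.

\begin{thm}\label{thm:long}
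Let $(M^n,g_0)$, $n\geq4$, be non-compact and the initial value of an admissible flow. If
\begin{equation}\label{eq:decay}
\liminf_{r\to+\infty}\ \sup_{x\in M}\ r^{-2}k(x,r)=0,
\end{equation}
then the flow extends to an admissible flow on $M\times[0,+\infty)$.
\end{thm}

Both results rest on a Harnack inequality. Hamilton's inequality \cite{Hamilton1993} requires non-negative curvature operator, and Brendle's \cite{Brendle2009} requires non-negative complex sectional curvature. To our knowledge, the following is the first one under weakly PIC1. In dimension three it only requires $\Ric\geq0$.

\begin{thm}\label{thm:harnack}
For $n\geq3$ and $\e\in(0,\frac12)$ there is $c(n,\e)>0$ with the following property. Let $g(t)$ be an admissible flow with $|\Rm|\leq K$ on $M\times[t_0-K^{-1},t_0+\tau]$, where
$$Kt_0\geq2,\qquad \tau\leq c\,t_0\,(Kt_0)^{-\frac12-\e}.$$
Then for all $t\in(t_0,t_0+\tau]$ and all tangent vectors $v$,
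$$\partial_t\Sc+2\langle\nabla\Sc,v\rangle+2\Ric(v,v)+\frac{2\Sc}{t-t_0}+\frac{2|v|^2}{t_0}+\frac{n}{4(t-t_0)^2}\geq0.$$
\end{thm}

What matters is the length of the time interval. During it, a point moving with speed $\sqrt K$ covers a distance $c\sqrt{t_0}\,(Kt_0)^{-\e}$, which is almost the full parabolic scale. We show that a point of very large curvature must shorten distances by about this amount, and that a bound on the average scalar curvature forbids it. This gives the Type III estimate, and it bounds the curvature by $(T-t)^{-\beta}$, with $\beta<2$, near a singular time $T$. Such singularities are then excluded by running the heat equation on a Busemann function.

Unlike \cite{ChanLee2026}, we assume that the bound on $k$ is uniform in $x$ and that a short-time solution exists. We do not settle whether every complete weakly PIC1 metric in dimension $n\geq4$ has such a solution.

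\section{Some preliminaries on Ricci flow}

We use Hamilton's convention, in which $R_{1212}$ is a sectional curvature. We write $\Box=D_t-\Delta$, where $D_t$ is the time derivative in Uhlenbeck's gauge, and $(\Rm*h)_{ab}=R_{acbd}h_{cd}$. The tensor $I$ has constant sectional curvature one. Distances and balls of $g(t)$ are $d_t$ and $B_t$, and $\kappa(t)=\sup_M|\Rm(g(t))|$.

If $\Rm\in\PIC$, then $R_{1313}+R_{2323}\geq0$ for orthonormal triples, $\Ric\geq0$, and $|\Rm|\leq C_n\Sc$. Hence $g(t)$ is non-increasing. If $\kappa\leq K$ on $[s,t]$, then by \cite[Lemma 8.3]{Perelman},
\begin{equation}\label{eq:dist}
d_s-C_n\sqrt K\,(t-s)\leq d_t\leq d_s.
\end{equation}

\subsection{An algebraic inequality}
Let $E$ be a Euclidean space with orthonormal basis $e_1,\dots,e_n$. For an algebraic curvature tensor $S$ on $\R e_0\oplus E$, put
$$Q(S)_{ijkl}=\sum_{p,q=1}^n\big(S_{ijpq}S_{klpq}+2S_{ipkq}S_{jplq}-2S_{iplq}S_{jpkq}\big).$$
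The following is a version of Wilking's argument \cite{Wilking} with a penalty term that is not invariant.

\begin{lma}\label{lma:alg}
Let $\psi,\varphi\geq0$ and $\nu\in\{0,1\}$. For $v,W\in E^\C$ with $W$ isotropic, put $X=\nu e_0+v$ and
$$F(v,W)=S(X,W,\bar X,\bar W)+\psi|v\cdot W|^2+\varphi|W|^2.$$
If $F$ attains its minimum at $(v,W)$ and $|W|=1$, then
\begin{align*}
Q(S)(X,W,\bar X,\bar W)\geq{}&2\psi^2|v\cdot W|^2-2\psi\nu\,S(e_0,W,e_0,\bar W)\\
&-2\varphi\sum_{p=1}^nS(e_p,W,e_p,\bar W)-4\psi\varphi.
\end{align*}
\end{lma}
\begin{proof}
We may assume $W=(e_1+ie_2)/\sqrt2$. Varying $v$ in the direction $\bar W$ gives $|S(X,W,e_1,e_2)|=\psi|v\cdot W|$. So the first term of $Q(S)$ is at least $2\psi^2|v\cdot W|^2$.

Let $W^\perp=\{\eta\in E^\C:\eta\cdot W=0\}$, the tangent space of the isotropic cone at $W$. On $(E^\C/\C W)\oplus W^\perp$ consider the Hermitian form and the linear form
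$$H(\xi,\eta)=S\big(\xi\wedge W+X\wedge\eta,\ \overline{\xi\wedge W+X\wedge\eta}\big),\qquad f_0(\xi,\eta)=\xi\cdot W+v\cdot\eta.$$
The Laplacian of $F$ along holomorphic curves through $(v,W)$ is non-negative. This means
$$H':=H+\psi|f_0|^2+\varphi|\eta|^2\geq0.$$

Let $\eta_\alpha$ be a unitary basis of $W^\perp$, and regard $\xi_\alpha=\bar\eta_\alpha$ as a basis of the first summand. We have $\sum_pe_p\otimes e_p=\sum_\alpha\eta_\alpha\otimes\xi_\alpha+\bar W\otimes W$. Inserting this and its conjugate, the last two terms of $Q(S)(X,W,\bar X,\bar W)$ become
$$q(H,H):=2\sum_{\alpha,\beta}\big(H_{\eta_\alpha\bar\eta_\beta}H_{\xi_\alpha\bar\xi_\beta}-H_{\eta_\alpha\bar\xi_\beta}H_{\xi_\alpha\bar\eta_\beta}\big).$$
For linear forms $f,f'$, the polarization of $q$ satisfies
$$q(|f|^2,|f'|^2)=\Big|\sum_\alpha\big(f(\eta_\alpha)f'(\xi_\alpha)-f(\xi_\alpha)f'(\eta_\alpha)\big)\Big|^2.$$
Thus $q\geq0$ on pairs of non-negative forms. Writing $H'$ as a sum of squares, the same formula gives
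\begin{align*}
q(H',|f_0|^2)&=H'(-v,W)=\nu S(e_0,W,e_0,\bar W)+\varphi,\\
q(H',|\eta|^2)&=\sum_\alpha H'(\xi_\alpha,0)=\sum_pS(e_p,W,e_p,\bar W)+\psi.
\end{align*}
The Lemma follows from $q(H,H)\geq-2\psi\,q(H',|f_0|^2)-2\varphi\,q(H',|\eta|^2)$.
\end{proof}

Every decomposable complex bivector $U=Y\wedge Z$ can be written as $v\wedge W$ with $W$ isotropic. Then $|v\cdot W|^2=|(Y\cdot Y)(Z\cdot Z)-(Y\cdot Z)^2|$ is a continuous function of $U$.

In maximum principle arguments on a compact time interval we use
$$\mu=\epsilon e^{\lambda t}\phi_0,$$
where $\phi_0\geq1$ is a smooth proper function with bounded gradient and Hessian. It exists because the curvature is bounded \cite{Hamilton1993}. We have $|\nabla\mu|\leq C\mu$ and $\Box\mu\geq(\lambda-C)\mu$.

The next estimate is essentially contained in the proof of \cite[Lemma 4.2]{BCW}.

\begin{lma}\label{lma:PIC2}
Along an admissible flow, for all complex $v$ and isotropic $W$,
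$$\Rm(v,W,\bar v,\bar W)+t^{-1}|v\cdot W|^2\geq0.$$
In particular the sectional curvature is at least $-t^{-1}$.
\end{lma}
\begin{proof}
Fix $t_1>0$ and put $\psi=(t-t_1+\delta)^{-1}$. Consider
$$F=(\Rm+\mu I)(v,W,\bar v,\bar W)+\psi|v\cdot W|^2$$
on unit decomposable bivectors. It is positive outside a compact set. Since $\Rm\in\PIC$, it is positive at $t=t_1$ if $\delta$ is small.

At a first zero we have $\mu\leq C$. Normalize $|W|=1$ and extend $v,W$ by parallel transport. Since $\Box\Rm=Q(\Rm)$, Lemma~\ref{lma:alg} with $\nu=\varphi=0$ gives
$$0\geq\Box F\geq(2\psi^2+\psi')|v\cdot W|^2+(\lambda-C)\mu.$$
This is impossible for $\lambda$ large, independently of $\epsilon$. Hence the inequality holds with $(t-t_1)^{-1}$ in place of $t^{-1}$, and we let $t_1\to0$.
\end{proof}

\subsection{Derivatives in directions of small Ricci curvature}
Recall Hamilton's tensors
$$P_{abc}=\nabla_aR_{bc}-\nabla_bR_{ac},\qquad M^0_{ab}=\nabla_cP_{cab}+R_{acbd}R_{cd}.$$
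By the second Bianchi identity, $P_{abc}=\nabla_dR_{abdc}$.

\begin{lma}\label{lma:interp}
Suppose a complete Ricci flow has $|\Rm|\leq1$, $\Ric\geq0$ and sectional curvature at least $-\psi$ on $M\times[t-1,t]$, where $0<\psi\leq1$. Then for $\theta\in(0,1)$ and every unit vector $e$ at time $t$,
$$|(\nabla\Ric)(e,e)|+|M^0(e,e)|\leq C(n,\theta)\,(\Ric(e,e)+\psi)^\theta.$$
\end{lma}
\begin{proof}
Let $t=0$ and pull the flow back by the exponential map at the foot point of $e$. Work on $P_r=B_r\times[-r^2,0]$, and put $P_r'=B_{r/2}\times[-r^2/2,-r^2/4]$. Take an orthonormal frame with $E_1=e$ at the origin, radially parallel at time $0$, and with $D_tE_a=0$. By Shi's estimates, all derivatives of the metric and of the frame are bounded.

Fix an integer $m\geq(1-\theta)^{-1}$; constants may depend on $m$. Put
$$f=\Ric(E_1,E_1)\geq0,\qquad N=\sup_{P_r}f+\psi+r^{2m},\qquad \omega=\nabla E_1.$$
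If $G$ has bounded derivatives of all orders, then comparison with its Taylor polynomial gives, for spatial derivatives of order $j\leq2$,
\begin{equation}\label{eq:taylor}
r^j\sup_{P_r}|\partial^jG|\leq C\Big(\sup_{P_r'}|G|+r^{2m}\Big).
\end{equation}

The tensor $\Rm+\psi I$ has non-negative sectional curvature. Hence $R_{1b1d}=O(N)$, and the Cauchy-Schwarz inequality gives $\Rm(E_1,Y,Z,Y)=O(\sqrt N)$ for unit $Y,Z$. By polarization and the first Bianchi identity, $R_{1bcd}=O(\sqrt N)$. So \eqref{eq:taylor} gives
$$\partial^jR_{1b1d}=O(r^{-j}N),\qquad \partial R_{1bcd}=O(r^{-1}\sqrt N).$$

At time $0$ the radial gauge gives $\omega=O(r\sqrt N)$. Moreover
$$\partial_t\langle\nabla_{\partial_k}E_1,E_b\rangle=-P(E_1,E_b,\partial_k)=O\big(r^{-1}\sqrt N+|\omega|\big).$$
Therefore $\omega=O(r\sqrt N)$ on $P_r$, and $\partial\omega=O(\sqrt N)$ by \eqref{eq:taylor}. Converting coordinate derivatives into covariant derivatives, we obtain
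\begin{equation}\label{eq:small}
|(\nabla\Ric)(e,e)|+|M^0(e,e)|\leq Cr^{-2}N.
\end{equation}
Using $\Box\Ric=2\Rm*\Ric$, we also obtain
\begin{align*}
\Box f={}&2(\Rm*\Ric)_{11}-4(\nabla_k\Ric)(\nabla_kE_1,E_1)\\
&-2\Ric(\Delta E_1,E_1)-2\Ric(\nabla_kE_1,\nabla_kE_1)=O(N).
\end{align*}

The parabolic Harnack inequality now gives $\sup_{P_r'}f\leq C(f(0,0)+r^2N)$. By \eqref{eq:taylor} with $j=0$,
$$N\leq C(f(0,0)+\psi+r^{2m})+Cr^2N.$$
For $r\leq r_1(n,m)$ the last term is absorbed. Take $r=r_1\min\{1,(f(0,0)+\psi)^{1/2m}\}$ in \eqref{eq:small}.
\end{proof}

\section{Harnack inequality under weakly PIC1}

For a positive function $a(t)$, let $S$ be the curvature tensor on $\R e_0\oplus TM$ with components
$$S_{abcd}=R_{abcd},\qquad S_{ab0c}=P_{abc},\qquad S_{0a0b}=M^0_{ab}+aR_{ab}.$$
Let $\Sigma=(e_0+v)\wedge W$. Suppose that at some point the vector fields $v,W$ satisfy
\begin{equation}\label{eq:jets}
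\nabla W=0,\qquad\Box W=2aW,\qquad\nabla v=\Ric+ag,\qquad\Box v=-2av.
\end{equation}
Then at that point
\begin{equation}\label{eq:hamilton}
\Box\big(S(\Sigma,\bar\Sigma)\big)=Q(S)(\Sigma,\bar\Sigma)+(a'+2a^2)\Ric(W,\bar W).
\end{equation}
For $a=\frac1{2t}$ this is \cite[Theorem 4.1]{Hamilton1993}, applied to the real and imaginary parts of $(v\wedge W,W)$; see also \cite{Brendle2009}. For general $a$, shift the origin of time so that $a=\frac1{2t}$ at the time considered. Only the term containing $a'$ changes.

\begin{proof}[Proof of Theorem~\ref{thm:harnack}]
Rescale so that $K=1$, put $\psi=(Kt_0)^{-1}$, and translate $t_0$ to $0$. By Lemma~\ref{lma:PIC2}, the sectional curvature is at least $-2\psi$ for $t\geq-1$. For $t\geq0$,
\begin{equation}\label{eq:spatial}
\Rm(v,W,\bar v,\bar W)+\psi|v\cdot W|^2\geq0.
\end{equation}
On $(0,\tau]$ take $a=t^{-1}$ and $\varphi=a^2/8$. The hypothesis reads $\tau\leq c\,\psi^{\e-\frac12}$. With $c\leq1$ it implies
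\begin{equation}\label{eq:psi}
\psi\leq c\,a^p\qquad\text{for }1\leq p\leq2+2\e.
\end{equation}

We claim that, for $\lambda$ large and independent of $\epsilon$,
$$F:=S(\Sigma,\bar\Sigma)+\psi|v\cdot W|^2+\varphi|W|^2+\mu|\Sigma|^2>0$$
whenever $W\neq0$ is isotropic. The cone of these $\Sigma$ is closed up by adding the decomposable bivectors of $TM^\C$. The function $F$ extends continuously to them, and it is positive on the non-zero ones by \eqref{eq:spatial}.

Since $\Ric\geq0$, we have $S(\Sigma,\bar\Sigma)\geq-C|\Sigma|^2$. So $F>0$ where $\mu>C$. With $U=v\wedge W$, \eqref{eq:spatial} also gives
$$F\geq\mu|U|^2-C|U||W|+(\varphi-C)|W|^2,$$
so $F>0$ for small $t$. Thus if the claim fails, $F$ has a first zero, at which $\mu\leq C$ and we may take $|W|=1$.

Extend $W$ as a positive function of time times its parallel transport, so that it stays isotropic, and extend $v$ so that \eqref{eq:jets} holds. Put $\rho=\Ric(W,\bar W)\geq0$. At the zero we have $\Box(v\cdot W)=0$ and $\nabla(v\cdot W)=(\Ric+ag)(W)$. Hence
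\begin{align*}
\Box(\psi|v\cdot W|^2)&=-2\psi|(\Ric+ag)W|^2\geq-C\psi\rho-4\psi a^2,\\
\Box(\varphi|W|^2)&=\varphi'+4a\varphi=a^3/4,\\
\Box(\mu|\Sigma|^2)&\geq(\lambda-C)\mu|\Sigma|^2-C\mu(1+a^2).
\end{align*}

Now apply Lemma~\ref{lma:alg} to $S+\mu I$, with $\nu=1$. The term $a\Ric$ enters $Q(S)(\Sigma,\bar\Sigma)$ only through $2R_{acbd}S_{0c0d}W_a\bar W_b$. So replacing $S$ by $S+\mu I$ changes it by at most $C\mu(|\Sigma|^2+a)$, and we get
$$Q(S)(\Sigma,\bar\Sigma)\geq-2\psi\big(M^0(W,\bar W)+a\rho\big)-\tfrac14a^2\rho-\tfrac12\psi a^2-C\mu(|\Sigma|^2+a^2).$$
By Lemma~\ref{lma:interp} with $\theta=1-2\e$, and by \eqref{eq:psi},
$$2\psi M^0(W,\bar W)\leq C\psi(\rho+a)^{\theta}\leq C\psi a^{-2\e}(\rho+a)\leq Cc\,a^2(\rho+a).$$

We add these inequalities to \eqref{eq:hamilton}, where $a'+2a^2=a^2$. If $c(n,\e)$ is small, then by \eqref{eq:psi},
$$0\geq\Box F\geq\tfrac14a^2\rho+\tfrac18a^3+(\lambda-C)\mu|\Sigma|^2-C\mu(1+a^2).$$
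As $\mu\leq C$, we have $C\mu a^2\leq\frac18a^3+C'\mu$. Since $|\Sigma|\geq1$, this is a contradiction for large $\lambda$. The claim follows.

Let $\epsilon\to0$, take $v$ real, and average over $W=(e_j+ie_k)/\sqrt2$ with $j\neq k$. This gives
$$\sum_jS(e_0+v,e_j,e_0+v,e_j)+\psi|v|^2+n\varphi\geq0.$$
Twice the sum equals $\partial_t\Sc+2a\Sc+2\langle\nabla\Sc,v\rangle+2\Ric(v,v)$. Scaling back completes the proof.
\end{proof}

\section{A-priori estimates from average curvature}

From now on $n\geq4$, so that $\Box\Sc\leq\Sc^2$ by \cite[Lemma 3.2]{ChanLee}. Write
$$m_t(r)=\sup_{x\in M}\fint_{B_t(x,r)}\Sc(g(t))\,d\mathrm{vol}_{g(t)}.$$
The total scalar curvature is also used to control loss of volume in \cite{CW,ChanLee2026}, with the help of a convex exhaustion. We use the backward heat equation instead.

\begin{lma}\label{lma:average}
There is $C_0(n)\geq1$ such that, along an admissible flow, $m_t(r)\leq C_0m_0(r)$ whenever $C_0\,t\,m_0(r)\leq1$.
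\end{lma}
\begin{proof}
Let $G$ be the heat kernel of $\partial_t-\Delta-\Sc$. We use two facts from \cite{ChanLee}, see Lemma 3.3 and Section 5 there:
$$\sup_y\int_MG(y,s;z,0)\,d\mathrm{vol}_{g_0}(z)<\infty,\qquad \Sc(y,s)\leq\int_MG(y,s;z,0)\Sc(z,0)\,d\mathrm{vol}_{g_0}(z).$$
Fix $x$, and for $s<t$ put
$$\phi(z,s)=\int_MG(y,t;z,s)\,e^{-d_t(x,y)/r}\,d\mathrm{vol}_{g(t)}(y).$$
Then $(\partial_s+\Delta)\phi=0$, and
$$(\partial_s+\Delta)|\nabla\phi|^2=2|\nabla^2\phi|^2+4\Ric(\nabla\phi,\nabla\phi).$$
Hence $|\nabla\phi|$ is a subsolution of the backward heat equation. The maximum principle gives $|\nabla\phi|\leq\phi/r$ for $s>0$, and by continuity for $s=0$.

Let $\Phi(s)=\int\phi\,d\mathrm{vol}_{g(s)}$ and $J(s)=\int\Sc\phi\,d\mathrm{vol}_{g(s)}$. By the two facts and the semigroup property, $\Phi(0)<\infty$ and $J(s)\leq J(0)$. Since $\phi$ varies by a bounded factor on each ball of radius $r$, a covering argument gives $J(0)\leq C_nm_0(r)\Phi(0)$.

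We have $\Phi'=-J$ on $(0,t)$. Using Fatou's Lemma at $s=0$,
$$\Phi(t)\geq\big(1-C_nt\,m_0(r)\big)\Phi(0)\geq\tfrac12\Phi(0).$$
So $J(t)\leq2C_nm_0(r)\Phi(t)$. Finally $\Phi(t)\leq C_n\V_{g(t)}(B_t(x,r))$ by volume comparison, while $\phi(\cdot,t)\geq e^{-1}$ on $B_t(x,r)$.
\end{proof}

Define $\beta\in(1,2)$ by $\frac1\beta=\frac12+\frac1{4n}$.

\begin{prop}\label{prop:apriori}
Let $g(t)$, $t\in[0,T)$, be an admissible flow with $m_t(r)\leq m$ for all $t$. Then
$$\kappa(t)\leq C(n,T,r,m)\,(T-t)^{-\beta}\qquad\text{for }t\in[T/2,T).$$
\end{prop}
\begin{proof}
We may assume $T=1$. For $T'\in(\frac12,1)$ let $\sigma(t)=\min\{t-\frac14,T'-t\}$ and $\Theta=\sup_{[1/4,T']}\kappa\,\sigma^\beta$. It suffices to bound $\Theta$ in terms of $n,r,m$. Suppose it is large.

Choose $(x,t_1)$ with $|\Rm|(x,t_1)\sigma(t_1)^\beta\geq\Theta/2$, and put $K=8|\Rm|(x,t_1)$. Then $K\geq\Theta$, $\sigma(t_1)\geq K^{-1/\beta}$, and $\kappa(t)\leq K$ for $|t-t_1|\leq\sigma(t_1)/2$. Put
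$$\tau=\tfrac1{10}K^{-1/\beta},\qquad t_0=t_1-2\tau,\qquad t_2=t_1+\tau.$$
As $K\to\infty$,
\begin{equation}\label{eq:scales}
\tau K\to\infty,\qquad\tau\sqrt K\to0,\qquad(\tau\sqrt K)^n/\tau\to\infty.
\end{equation}
For large $K$, Theorem~\ref{thm:harnack} with $\e=\frac1{8n}$ applies on $[t_0,t_2]$.

\begin{claim}
There is $z\in M$ such that $D:=d_{t_1}(x,z)$ satisfies $c_n\tau\sqrt K\leq D\leq C_n\tau\sqrt K$ and $d_{t_2}(x,z)\leq D/10$.
\end{claim}
\begin{proof}[Proof of Claim]
Let $l$ be Perelman's reduced distance based at $(x,t_2)$, evaluated at time $t_1$, and let $s=t_2-t$. By \cite[Section 7]{Perelman}, almost everywhere
$$|\nabla l|^2+\Sc=\frac l\tau-\tau^{-3/2}\int_0^\tau s^{3/2}H(X)\,ds.$$
Here $X$ is the velocity of the minimizing $\mathcal L$-geodesic, and
$$H(X)=\partial_t\Sc-s^{-1}\Sc-2\langle\nabla\Sc,X\rangle+2\Ric(X,X).$$
Theorem~\ref{thm:harnack} gives $H(X)\geq-s^{-1}(2\Sc+|X|^2)-n\tau^{-2}$. Since $\int_0^\tau\sqrt s\,(\Sc+|X|^2)\,ds=2\sqrt\tau\,l$, we obtain
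$$|\nabla l|^2+\Sc\leq(5l+n)/\tau.$$
Thus $\sqrt{5l+n}$ is $\frac52\tau^{-1/2}$-Lipschitz, and it is at least $c_n\sqrt{\tau K}$ at $x$.

There is a point $z$ with $l(z)\leq n/2$ \cite[Section 7.1]{Perelman}. By \eqref{eq:scales}, $D\geq c_n\tau\sqrt K$. Since $g(t_2)\leq g(t)$, the Cauchy-Schwarz inequality along the $\mathcal L$-geodesic to $z$ gives
$$d_{t_2}(x,z)\leq\int_0^\tau|X|\,ds\leq\sqrt{2n\tau}\leq D/10.$$
The upper bound for $D$ follows from \eqref{eq:dist}.
\end{proof}

Let $V=\V_{g(t_1)}(B_{t_1}(x,r))$. For $t\in[t_1,t_2]$ we have $B_t(x,r)\subset B_{t_1}(x,2r)$ by \eqref{eq:dist}. Hence
\begin{equation}\label{eq:total}
\int_{B_t(x,r)}\Sc\,d\mathrm{vol}_{g(t)}\leq C_nmV.
\end{equation}
The sets $E_1=B_{t_1}(x,D/10)$ and $E_2=B_{t_1}(z,D/10)$ have $g(t_1)$-volume at least $c_n(D/r)^nV$. By \eqref{eq:total} and \eqref{eq:scales}, each keeps at least half of its volume up to time $t_2$. Denote their $g(t_2)$-volumes by $V_1$ and $V_2$.

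For $y_j\in E_j$, the Claim gives $d_{t_1}(y_1,y_2)-d_{t_2}(y_1,y_2)\geq D/2$. On the other hand, $-\partial_td_t(y_1,y_2)$ is almost everywhere at most the integral of $\Sc$ along the minimizing geodesic. Integrate over $E_1\times E_2$ with respect to $d\mathrm{vol}_{g(t_2)}\leq d\mathrm{vol}_{g(t)}$. The segment inequality \cite[Theorem 2.11]{CC} at each time, together with \eqref{eq:total}, yields
$$\tfrac12D\,V_1V_2\leq C_nD\,(V_1+V_2)\,\tau mV.$$
So $(D/r)^n\leq C_nm\tau$. This contradicts \eqref{eq:scales} when $K$ is large.
\end{proof}

\section{Long-time existence of Ricci flow}

In this section we prove Theorem~\ref{thm:long}. Extend the flow by Shi's Theorem \cite{Shi1989} to a maximal admissible flow on $[0,T)$. Suppose $T<\infty$, so that $\kappa$ is unbounded as $t\to T$. By \eqref{eq:decay} and Lemma~\ref{lma:average}, there are $r_j\to\infty$ with
\begin{equation}\label{eq:flat}
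\sup_{t<T}m_t(r_j)\to0.
\end{equation}
By Proposition~\ref{prop:apriori}, $\kappa(t)\leq K(t):=C(T-t)^{-\beta}$ on $[T/2,T)$. We take $C$ so large that $K\geq1+4/T$. Constants in this section may depend on the flow, but not on base points.

For symmetric tensors, write $h\geq_2h'$ if $\tr_\sigma h\geq\tr_\sigma h'$ for every two-plane $\sigma$. If $u$ solves the heat equation along the flow, then $\nabla^2u$ solves
$$\Box h=2\Rm*h.$$
So do $\Ric$ and $\Gamma:=g+2t\Ric$. Our aim is to construct $u$ with bounded gradient whose Hessian dominates the Ricci curvature near a singular point.

\begin{lma}\label{lma:weighted}
For $\lambda>0$ there is $C_\lambda$ with the following property. Let $\frac34T\leq s<s'<T$, and let $\eta$ be a smooth bounded symmetric tensor on $M\times[s,s']$ with $\Box\eta\geq_22\Rm*\eta$. If $\eta\geq_2-\delta e^{\lambda d_s(x,\cdot)}g$ at time $s$, then
$$\eta\geq_2-C_\lambda\delta\,e^{\lambda d_t(x,\cdot)}\,\Gamma\qquad\text{on }M\times[s,s'].$$
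\end{lma}
\begin{proof}
Let $\gamma=\frac12+\frac1{8n}$. Then $\beta\gamma<1$, so $\int^TK^\gamma\,dt<\infty$. Lemma~\ref{lma:PIC2} and the rescaled Lemma~\ref{lma:interp}, with $\theta=\frac32-\gamma$, give
$$|(\nabla\Gamma)(e,e)|\leq CK^\gamma\,\Gamma(e,e).$$
Let $\tilde d=(1+d_t^2(x,\cdot))^{1/2}$. By \eqref{eq:dist} and Laplacian comparison, $\Box\tilde d\geq-C\sqrt K$ in the barrier sense. Put
$$w=2\delta\exp\Big(\lambda\tilde d+B\int_s^tK^\gamma\Big).$$
If $B=B(\lambda)$ is large, then $(\Box w)\Gamma(e,e)>2|\nabla w|\,|(\nabla\Gamma)(e,e)|$ for all unit $e$.

The tensor $h=\eta+w\Gamma$ has positive two-traces at time $s$ and outside a compact set. Suppose $\tr_\sigma h$ has a first zero. Then $\sigma$ is spanned by eigenvectors $e_1,e_2$ for the two lowest eigenvalues, $h_{11}+h_{22}=0$, and $h_{kk}\geq0$ for $k\geq3$. Hence
$$\tr_\sigma(\Rm*h)=\sum_{k\geq3}(R_{1k1k}+R_{2k2k})h_{kk}\geq0.$$
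Extending $\sigma$ by parallel transport gives $\Box\tr_\sigma h>0$, a contradiction.
\end{proof}

Choose $(x_i,t_i)$ such that $K_i:=2|\Rm|(x_i,t_i)\to\infty$ and $\kappa\leq K_i$ on $[T/2,t_i]$. Fix $\frac34T\leq s_1<s<s_2<T$.

\begin{prop}\label{prop:potential}
There is $\lambda>0$ with the following property. For each $\delta>0$ there are $C_*$ and, for infinitely many $i$, functions $U_i\in C_c^\infty(M)$ such that at time $s$
$$|\nabla U_i|\leq C_*,\qquad\nabla^2U_i-\Ric\geq_2-\delta e^{\lambda d_s(x_i,\cdot)}g.$$
\end{prop}
\begin{proof}
We deform a Busemann function by the heat equation, as Ni-Tam \cite{NiTam} did in the K\"ahler case. Write $d$ for the distance to $x_i$. By \eqref{eq:dist}, it changes by a bounded amount during $[s_1,s_2]$.

The pointed flows $(M,g(t),x_i)$ may collapse. By \cite[Theorem 5.12]{Lott}, a subsequence converges on $[s_1,s_2]$ to a Ricci flow on a closed Riemannian groupoid. Concretely, the pull-backs by exponential maps converge smoothly to charts related by local isometries, and the orbit space $Y$ is the pointed Gromov-Hausdorff limit. Geodesics continue indefinitely from chart to chart, and shortest paths in $Y$ are geodesics. Functions on $M$ with locally uniform derivative bounds subconverge to smooth functions on the charts, invariant under the local isometries.

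Choose $\varrho_i\to\infty$ so slowly that the Gromov-Hausdorff distance between $B_s(x_i,3\varrho_i)$ and the corresponding ball of $Y$ tends to zero.

\emph{Step 1: a caloric function.} At time $s_1$, let $b_i=\varrho_i-d_{s_1}(\cdot,M\setminus B_{s_1}(x_i,\varrho_i))$, so that $b_i\leq d$. Let $\hat b_i=\vartheta_i(b_i)$. Here $\vartheta_i$ is the identity below $\varrho_i/2$, is constant above $\varrho_i/2+1$, and satisfies $0\leq\vartheta_i'\leq1$ and $|\vartheta_i''|\leq C$.

By Hessian comparison, $\nabla^2b_i\geq-\lambda_0g$ on $\{b_i\leq\varrho_i/2+1\}$ in the support sense, for some fixed $\lambda_0>0$. Since $R_{1313}+R_{2323}\geq0$, the second variation formula also bounds its two-traces orthogonal to the gradient from below by $-C/\varrho_i$. Hence $\nabla^2\hat b_i\geq-Cg$ everywhere, and
$$\nabla^2e^{\lambda_0\hat b_i}\geq_2-o(1)\,e^{2\lambda_0d}g\qquad\text{as }i\to\infty.$$
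Here the region $\{b_i\geq\varrho_i/2\}$ is handled by $d\geq\varrho_i/2$. Smoothing by Riemannian convolution at a small radius \cite{Wu}, we obtain a function $w_i$ with the same property, with bounded derivatives, and within a factor $2$ of $e^{\lambda_0\hat b_i}$.

Let $u_i$ be the bounded solution of the heat equation with $u_i(s_1)=w_i^2$. Comparison with $\exp(2\lambda_0\hat b_i-Ct)$ and $\exp(2\lambda_0\tilde d+Ct)$ gives
\begin{equation}\label{eq:growth}
C^{-1}e^{2\lambda_0\hat b_i}\leq u_i\leq Ce^{2\lambda_0d}\qquad\text{on }[s_1,s_2].
\end{equation}
Interior estimates give the same upper bound for the derivatives of $u_i$ at later times. Pass to a limit $u>0$.

Put $\lambda=3\lambda_0$, $\zeta(t)=\frac12(s_1/t)^2$ and $\eta=\nabla^2u_i-\zeta\,u_i^{-1}du_i\otimes du_i$. Since $\Box\,du_i=0$,
\begin{align*}
\Box\eta-2\Rm*\eta={}&\frac{2\zeta}{u_i}\Big(\nabla^2u_i-\frac{du_i\otimes du_i}{u_i}\Big)^2\\
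&+\frac{2\zeta}{u_i}\Big(\Rm(\cdot,\nabla u_i,\cdot,\nabla u_i)+\frac{du_i\otimes du_i}t\Big).
\end{align*}
This is $\geq_20$ by Lemma~\ref{lma:PIC2}. At time $s_1$ we have $\eta=2w_i\nabla^2w_i\geq_2-o(1)e^{\lambda d}g$. By Lemma~\ref{lma:weighted}, on $(s_1,s_2)$,
\begin{equation}\label{eq:convex}
\nabla^2u_i\geq_2-o(1)e^{\lambda d}g,\qquad\nabla^2u\geq_2\zeta\,u^{-1}du\otimes du.
\end{equation}

\emph{Step 2: null planes.} Work in the limit at time $s$, and call $\sigma$ null if $\tr_\sigma\nabla^2u=0$. We claim that $\tr_\sigma\Ric=0$ on every null plane.

Put $h=\nabla^2u$, and consider $f=h_{11}+h_{22}\geq0$ on the orthonormal frame bundle. It satisfies $\Box f=2\langle Z,h\rangle$, where $Z_{kl}=R_{1k1l}+R_{2k2l}$. On $\sigma=\mathrm{span}\{e_1,e_2\}$ the form $Z$ is a multiple of $g$, and on $\sigma^\perp$ it is non-negative. For $k\geq3$, the entries $h_{1k},h_{2k}$ are multiples of vertical first derivatives of $f$. For a unit vector $e\perp\sigma$, the number $4h(e,e)-2f$ is a sum of two vertical second derivatives of $f$. Therefore, locally,
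$$\Box f\geq-Cf-C|Df|+C\inf_{|\xi|\leq1}D^2f(\xi,\xi).$$
By Bony's maximum principle in the form \cite[Proposition 4]{BS2008}, null planes are invariant under parallel transport. So they span an invariant parallel distribution $\mathcal N$. By \eqref{eq:convex}, $\nabla u\perp\mathcal N$.

Let $\Sc_{\mathcal N}=\tr_{\mathcal N}\Ric$, and suppose $\Sc_{\mathcal N}(y)=2\delta_0>0$ at some point $y$. For $L>0$, let $\Omega_L\subset Y$ be the closed set of points $z$ such that $\Sc_{\mathcal N}\leq\delta_0$ along all geodesics of length at most $L$ that start at $z$ tangent to $\mathcal N$. The metric is locally a product with respect to $\mathcal N\oplus\mathcal N^\perp$. So $\Omega_L$ is invariant under moving along $\mathcal N^\perp$.

The set $\Omega_L$ is non-empty. Indeed, by \eqref{eq:flat} and volume comparison, $B_s(x_i,r_j)$ contains a ball of radius $L+1$ on which the average of $\Sc$ tends to zero as $j\to\infty$, uniformly in $i$. As $|\nabla\Sc|$ is bounded, $\Sc\leq\delta_0$ on the concentric ball of radius $L$ once $j$ is large. This passes to the limit.

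By the first variation formula, a shortest geodesic from $y$ to $\Omega_L$ is tangent to $\mathcal N$. Its length then exceeds $L$, because $\Sc_{\mathcal N}(y)>\delta_0$. Letting $L\to\infty$, we get a ray $c$ in $Y$ tangent to $\mathcal N$, and $u$ is constant along it.

On the other hand, let $y_i\to c(\ell)$. By the choice of $\varrho_i$ and \eqref{eq:dist}, there is a point outside $B_{s_1}(x_i,\varrho_i)$ within $g(s_1)$-distance $\varrho_i-\ell+C$ of $y_i$. So $\hat b_i(y_i)\geq\ell-C$ for large $i$, with $C$ independent of $\ell$. By \eqref{eq:growth}, $u(c(\ell))\to\infty$. This contradiction proves the claim.

\emph{Step 3: the potential.} Choose $L$ so that $\Ric\leq\frac\delta2e^{\lambda d}g$ at time $s$ on $\{d\geq L\}$. By Step 2 and compactness, there is $N$ such that $N\nabla^2u-\Ric\geq_2-\frac\delta2g$ on the closed ball of radius $L+1$ in the limit. Hence $N\nabla^2u_i-\Ric\geq_2-\delta g$ on $\{d\leq L\}$ for large $i$.

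Let $\chi_i$ be cut-off functions with uniformly bounded gradient and Hessian, equal to $1$ on $\{d\leq L'\}$ and supported in $\{d\leq 2L'\}$. Put $U_i=N\chi_iu_i(s)$. Then
$$|\nabla^2U_i|\leq CNe^{2\lambda_0d}\leq\tfrac\delta2e^{\lambda d}\qquad\text{on }\{d\geq L'\},$$
if $L'>L$ is large. On $\{L\leq d\leq L'\}$ we use \eqref{eq:convex}. This gives the required inequality for large $i$, and $|\nabla U_i|$ is bounded independently of $i$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:long}]
Take $U_i$ from Proposition~\ref{prop:potential}, with $4TC_\lambda\delta\leq1$, and evolve it by the heat equation from time $s$. Since $\Box|\nabla U_i|^2=-2|\nabla^2U_i|^2$, the bound $|\nabla U_i|\leq C_*$ persists. Since also $\Box|\nabla^2U_i|^2\leq C_n\kappa|\nabla^2U_i|^2$, Bernstein's argument on $[t_i-K_i^{-1},t_i]$ gives
$$|\nabla^2U_i|(x_i,t_i)\leq C_nC_*\sqrt{K_i}.$$
Apply Lemma~\ref{lma:weighted} to $\nabla^2U_i-\Ric$, and take the trace at $(x_i,t_i)$. We get
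$$\Delta U_i\geq\Sc-C_\lambda\delta(n+2T\Sc)\geq c_nK_i-C.$$
These two inequalities are incompatible as $K_i\to\infty$. Hence $T=\infty$.
\end{proof}

\section{Application to volume growth}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Theorem~\ref{thm:long}, the flow exists for all time. Given $t\geq r_0^2$, put $r^2=2C_0\Lambda t$. By Lemma~\ref{lma:average}, $m_s(r)\leq(2t)^{-1}$ for $s\leq2t$. Rescale so that $t=1$, and apply Proposition~\ref{prop:apriori} with $T=2$. This gives (I), and we may take $A\geq1$.

Now lift the flow to the universal cover $\tilde M$ and fix $x\in\tilde M$. We use a lifting argument in the spirit of \cite{ChauTam}. For $t\geq r_0^2$, the number $\rho(t)=\sqrt{t/A}$ is less than the conjugate radius of $g(t)$. We claim that the injectivity radius at $x$ is at least $\rho(t)/20$.

Otherwise, at some time $t_1\geq r_0^2$ there is a non-constant geodesic loop $c$ at $x$ of length less than $\rho(t_1)/10$. Since $g(t)$ is non-increasing, $c$ lifts through $\exp_x^{g(t)}$ to a path starting at $0$ for each $t\geq t_1$. Its endpoint $w(t)$ is continuous in $t$ and is mapped to $x$. The exponential map is injective near $0$, locally uniformly in $t$. So $\{t:w(t)=0\}$ is open and closed, and it is empty because $w(t_1)\neq0$.

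However, $c$ is null-homotopic through loops at $x$ of bounded $g(t_1)$-length. For large $t$ these loops are shorter than $\rho(t)$. Then the homotopy lifts and $w(t)=0$. This proves the claim.

It follows that $\V_{g(t)}(B_t(x,\rho(t)/20))\geq c_n(t/A)^{n/2}$. By \eqref{eq:dist}, this ball lies in $B_0(x,C_n\sqrt{At}+C')$, where $C'$ is independent of $t$. As volumes are non-increasing, letting $t\to\infty$ gives (II) with $v=c_nA^{-n}$.

Finally, the closures of the balls $B_t(x,\rho(t)/40)$ are smoothly embedded discs, and any given compact set lies in the interior of these discs for all large $t$. So $\tilde M$ is an increasing union of such discs, and it is diffeomorphic to $\R^n$, as in \cite{HeLee}. This proves (III).
\end{proof}

\begin{rem}\label{rem:example}
Let $S^1$ act diagonally on the flat product $\C^2\times S^1$, by the Hopf action on the first factor. The quotient is diffeomorphic to $\R^4$, and its circle fibres have bounded length. So it has cubic volume growth. By O'Neill's formula, its sectional curvatures lie between $0$ and $C(1+d^2)^{-1}$, where $d$ is the distance to the origin. It follows that $k(x,r)$ is uniformly bounded. Thus (II) fails under non-negative sectional curvature alone.
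\end{rem}

\end{document}
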